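\documentclass[a4paper,12pt]{article}
\usepackage[a4paper,total={6.5in,8.5in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\title{The Expected Number of Pareto Optima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We count the Pareto optima of problems with $n$ binary variables, one arbitrary objective, and $d$ linear objectives whose coefficients have densities bounded by $\phi$. For $d\ge2$, the known bounds on the largest possible expected number, $\Omega(n^{d-1.5}\phi^d)$ and $O(n^{2d}\phi^{d(d+1)/2})$, disagree in both exponents.

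We determine both exponents. The expected number never exceeds $2(4dn^2\phi+1)^d$, and there are instances in which it is at least a constant times $(n^2\phi/\ln n)^d$. If some coefficients may be fixed at zero, the exact order is $(n^2\phi)^d$.

The lower bound comes from an integral formula for instances in which all objectives are random. For Gaussian coefficients we show that the expected number is of exact order $(n^2/\ln n)^d$.
\end{abstract}

\section{Introduction}

A decision maker with several objectives usually starts by discarding all dominated solutions. With $n$ binary variables, exponentially many solutions can survive this step. In applications the surviving set tends to be much smaller, and smoothed analysis offers an explanation: once the coefficients are subject to noise, the expected number of Pareto optima is polynomial in $n$. For three or more objectives, the degree of this polynomial has been an open problem; see Moitra and O'Donnell (2012), Brunsch and R\"oglin (2015), and the survey by R\"oglin (2021). This paper determines the degree.

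In the standard model, an adversary chooses the feasible set, one objective, and a density bounded by $\phi$ for each coefficient of $d$ further, linear objectives. In the zero-preserving variant, the adversary may also fix coefficients at zero. Our first results concern these two models. The remaining ones concern fully random instances, in which all binary vectors are feasible and the items are i.i.d.

We show that the expected number of Pareto optima is at most $2(4dn^2\phi+1)^d$, for arbitrary densities and also in the zero-preserving model. The same order holds for all moments. The argument is short. Few Pareto optima are undominated by a clear margin, and the others are only a fraction of the Pareto optima of smaller instances.

Next, we show that a fully random instance, such as a knapsack problem with uniform weights and profits, has $\Omega((n^2/\ln n)^d)$ Pareto optima in expectation. Stacking copies of it gives the lower bound $\Omega((n^2\phi/\ln n)^d)$ in the standard model. For Gaussian items we prove a matching upper bound, so the logarithm is a real feature of these instances. Table~\ref{tab} compares the results with the best earlier bounds known to us.

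\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\toprule
 & Earlier work & This paper\\
\midrule
Standard model, upper bound & $O(n^{2d}\phi^{d(d+1)/2})$ & $O(n^{2d}\phi^d)$\\
Standard model, lower bound, $d\ge2$ & $\Omega(n^{d-1.5}\phi^d)$ & $\Omega(n^{2d}\phi^d/\ln^d n)$\\
Zero-preserving model & $O((n\phi)^{d^3+d^2+d})$ & $\Theta(n^{2d}\phi^d)$\\
Fully random Gaussian instance & $\Omega(n^d)$ & $\Theta(n^{2d}/\ln^d n)$\\
\bottomrule
\end{tabular}
\caption{The expected number of Pareto optima for fixed $d$.}\label{tab}
\end{table}

Our integral formula is modeled on the method by which Herings, Predtetchinski, and Seel (2026) count pairwise stable networks, which has its roots in Knuth (1976). They condition on the utilities at a candidate network and sum over all candidates link by link, so that an exponentially long sum becomes the integral of a product. They then sort pairs of candidates by Hamming distance, a quantity that also appears in Section~5.2. The new difficulty is that a solution may be dominated by any other solution, and not only by a neighbor. We handle it by conditioning on the values of the items at given prices, and by tuning the prices so that the expected number of dominating solutions is a small constant.

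The smoothed analysis of Pareto sets begins with Beier and V\"ocking (2004). For $d=1$ the order is $n^2\phi$: the upper bound is due to Beier, R\"oglin, and V\"ocking (2007), and the lower bound to Brunsch, Goyal, Rademacher, and R\"oglin (2014). R\"oglin and Teng (2009) give the first polynomial bound for every $d$, and Moitra and O'Donnell (2012) improve it to $2(4\phi d)^{d(d+1)/2}n^{2d}$. Brunsch and R\"oglin (2015) obtain $O(n^{2d}\phi^d)$ for quasiconcave densities, study higher moments, and introduce the zero-preserving model. The two earlier lower bounds in Table~\ref{tab} are from Brunsch et al.\ (2014).

Several tools come from elsewhere. Isolating one coefficient, as in Lemma~\ref{lem:gap}, is the loser-gap argument of the literature just cited. Multiplying a Pareto set by translated copies follows Brunsch et al.\ (2014). Our change of measure is a form of planting, as in Achlioptas and Coja-Oghlan (2008). Section~5.1 adapts the analysis of integrality gaps in Dyer and Frieze (1989) and of subset sums in Lueker (1998). An integrality gap of order $\ln^2n/n$ already points to the exponent $2d$, with a loss of $\ln^{2d}n$, although we have not seen this consequence drawn.

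Section~2 sets up the models. Section~3 studies the probability that a solution is Pareto optimal. Section~4 contains the bounds on the expected number, Section~5 treats the Gaussian case, and Section~6 lists what remains open.

\section{The Multiobjective Model with Random Coefficients}

Fix $d\ge1$. An \emph{instance} consists of a set of solutions $S\subseteq\{0,1\}^n$, a function $V_0:S\to\R$, and linear functions $V_k(x)=\sum_{i=1}^n v_{ki}x_i$ for $k=1,\dots,d$. We call the indices $i$ \emph{items} and write $V=(V_0,\dots,V_d)$. All objectives are maximized. Inequalities between vectors hold coordinatewise, and $|\cdot|$ is the Euclidean norm.

\begin{defn}[Pareto optimality]
A solution $y$ \emph{dominates} $x$ if $V(y)\ge V(x)$ and $V(y)\ne V(x)$. A solution is \emph{Pareto optimal} if no solution dominates it. We let $N$ be the number of distinct vectors $V(x)$ with $x$ Pareto optimal.
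\end{defn}

\begin{defn}[Smooth instances]
An instance is \emph{$\phi$-smooth} if $S$ and $V_0$ are deterministic and the coefficients $v_{ki}$ are independent, each with a density on $[-1,1]$ that is bounded by $\phi$. In a \emph{zero-preserving} $\phi$-smooth instance, some coefficients may instead be identically zero. The suprema of $\E(N)$ over these two classes are denoted by $\Pi(n,\phi)$ and $\Pi_0(n,\phi)$, respectively.
\end{defn}

\begin{defn}[Fully random instances]
Let $f$ be a density on $\R^{d+1}$. In the \emph{fully random instance}, $S=\{0,1\}^n$ and $V(x)=\sum_i x_iv_i$, where $v_1,\dots,v_n$ are i.i.d.\ with density $f$. We then write $N_n$ for $N$. The density is \emph{regular} if $f(v)(1+|v|)^{d+4}$ is bounded, and $f$ is bounded away from zero near some point whose coordinates sum to zero.
\end{defn}

The standard Gaussian density is regular. So is the uniform density on $[-1,0]\times[0,1]^d$, which describes a knapsack problem with one weight and $d$ profits.

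In a fully random instance, distinct solutions have distinct values in every objective almost surely. The \emph{flip vector} of item $i$ at $x$ is $w_i^x=(1-2x_i)v_i$. Switching the items in a set $D$ changes $V(x)$ by $w^x(D)=\sum_{i\in D}w^x_i$, and we use this notation for other sums over $D$ as well. Almost surely, $x$ is Pareto optimal if and only if no nonempty $D$ satisfies $w^x(D)\ge0$.

Throughout, $L=\ln n$. The letters $c$ and $C$ denote positive constants that depend only on $d$ and $f$ and may change from line to line.

\section{The Probability that a Solution Is Pareto Optimal}

We first turn a sum over all solutions into an integral of a product. We then use this formula to find a distribution of flip vectors under which a solution is often Pareto optimal. Let $\bar f(w)=f(w)+f(-w)$.

\begin{thm}\label{thm:formula}
For the fully random instance and every measurable $G\ge0$,
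\[
\E\Big(\sum_{x\in\{0,1\}^n}G(w^x_1,\dots,w^x_n)\Big)=\int G(w_1,\dots,w_n)\prod_{i=1}^n\bar f(w_i)\,dw_1\cdots dw_n .
\]
In particular, $\E(N_n)$ is the integral of $\prod_i\bar f(w_i)$ over the set where no nonempty $D$ satisfies $w(D)\ge0$.
\end{thm}

\begin{proof}
The flip vectors at $x$ have joint density $\prod_i f((1-2x_i)w_i)$. Summing over $x_i\in\{0,1\}$ for each item gives $\prod_i\bar f(w_i)$.
\end{proof}

Write $w_i=(w_{0i},a_i)$ with $a_i\in\R^d$. Given prices $\theta\in\R^d$ and a scale $\beta>0$, the \emph{value} of item $i$ is $t_i=\beta(w_{0i}+\theta\cdot a_i)$. We define
\[
\sigma(t)=\frac1{1+e^{-t}},\qquad \psi(t)=\ln(1+e^t),\qquad z_i=(t_i,a_i),
\]
\[
\Lambda=\sum_i\psi(t_i),\qquad \Gamma=\sum_i\sigma(t_i)z_i .
\]
Since $\bar f$ is even and $\sigma(t)+\sigma(-t)=1$, the function $\sigma(-t_i)\bar f(w_i)$ is a probability density in $w_i$. Let $\pr_{\theta,\beta}$ make $w_1,\dots,w_n$ i.i.d.\ with this density. As $\sigma(-t)=e^{-\psi(t)}$, Theorem~\ref{thm:formula} becomes
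\begin{equation}\label{eq:tilt}
\E\Big(\sum_xG(w^x_1,\dots,w^x_n)\Big)=\E_{\theta,\beta}\big(e^\Lambda G\big).
\end{equation}

From now on $f$ is regular. There are then $\eta\in(0,1/2)$ and a cube $Q\subset\R^d$ such that $f(s-\theta\cdot a,a)\ge c$ whenever $|s|\le\eta$, $a\in Q$, and $\theta\in\Theta=[1-\eta,1+\eta]^d$. For $\theta\in\Theta$, the density $q(t,a)=\beta^{-1}\sigma(-t)\bar f(t/\beta-\theta\cdot a,a)$ of $z_i$ therefore satisfies
\begin{equation}\label{eq:q}
\begin{array}{ll}
q(t,a)\le C\beta^{-1}\sigma(-t)(1+|a|)^{-d-4} & \text{for all }(t,a),\\[2pt]
q(t,a)\ge c\beta^{-1}\sigma(-t) & \text{if }|t|\le\eta\beta\text{ and }a\in Q.
\end{array}
\end{equation}
In particular, the conditional density of $a_i$ given $t_i$ is at most $C$ when $|t_i|\le\eta\beta$.

We next choose the scale. For a constant $\delta>0$ to be fixed below, define $H$ by
\begin{equation}\label{eq:H}
e^H=\delta\,(n/L)^d\,L^{(d+1)/2}.
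\end{equation}
For large $n$ we have $dL/2\le H\le2dL$. The mean $\E_{\theta,\beta}(\Lambda)$ is continuous in $(\theta,\beta)$, and by \eqref{eq:q} it lies between $cn/\beta$ and $Cn/\beta$ when $\beta\ge1/\eta$. Let $\beta(\theta)$ be the smallest $\beta\ge1/\eta$ at which this mean equals $H$. Then
\[
cn/L\le\beta(\theta)\le Cn/L,
\]
with constants that do not depend on $\delta$. We abbreviate $\pr_{\theta,\beta(\theta)}$ to $\pr_\theta$.

Finally, fix balls $K_0,\dots,K_d\subset[1/2,1]\times Q$ with linearly independent centers. We take their radii so small that for every $\xi\in\R^{d+1}$ there is a $j$ with
\begin{equation}\label{eq:balls}
|\xi\cdot z|\ge c|\xi|\quad\text{for all }z\in K_j.
\end{equation}

The next proof uses two published estimates.
\begin{itemize}
\item Bentkus (2003): let $X_1,\dots,X_n$ be i.i.d.\ in $\R^m$ with mean zero and identity covariance. The probability that $n^{-1/2}\sum_iX_i$ lies in a convex set differs from its standard Gaussian counterpart by at most $400\,m^{1/4}\,\E|X_1|^3/\sqrt n$.
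\item Bobkov and Chistyakov (2014): a sum of $j$ independent vectors in $\R^d$ with densities bounded by $M$ has a density bounded by $M(e/j)^{d/2}$.
\end{itemize}

\begin{lem}\label{lem:good}
There are positive constants $A$, $c_1$, and $\delta$ such that, for large $n$ and all $\theta\in\Theta$, the following four conditions hold simultaneously with $\pr_\theta$-probability at least $L^{-1/2}$:
\begin{enumerate}
\item[(i)] $H-A\le\Lambda\le H$;
\item[(ii)] $|\Gamma|\le\sqrt L$;
\item[(iii)] each ball $K_j$ contains at least $c_1L$ of the points $z_i$;
\item[(iv)] no nonempty $D$ satisfies $w(D)\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Conditions (i) and (ii).} The vector $(\Lambda,\Gamma)$ is the sum of the i.i.d.\ vectors $Y_i=(\psi(t_i),\sigma(t_i)z_i)\in\R^{d+2}$. Its mean is $(H,0)$, because $\sigma(t_i)\sigma(-t_i)\bar f(w_i)z_i$ is an odd function of $w_i$. By \eqref{eq:q}, $\E_\theta|Y_1|^j\le C/\beta$ for $j=1,2,3$.

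The functions $\psi(t)$ and $t\sigma(t)$, together with the $d$ coordinates of $\sigma(t)a$, are linearly independent on $[1/2,1]\times Q$. Hence \eqref{eq:q} also gives $\E_\theta(\xi\cdot Y_1)^2\ge c/\beta$ for unit vectors $\xi$, whereas $(\E_\theta\,\xi\cdot Y_1)^2\le C/\beta^2$. It follows that the covariance matrix of $(\Lambda,\Gamma)$ has its eigenvalues in $[cL,CL]$, and that the error in the estimate of Bentkus is at most $C\sqrt{\beta/n}\le C/\sqrt L$.

For fixed $A$ and large $n$, the approximating Gaussian gives probability at least $cA/\sqrt L$ to the convex set described by (i) and (ii). We can thus fix $A$, independently of $\delta$, such that
\begin{equation}\label{eq:window}
\pr_\theta\big(\text{(i) and (ii)}\big)\ge\frac2{\sqrt L},\qquad \pr_\theta\big(\text{(i)}\big)\le\frac C{\sqrt L}.
\end{equation}

\emph{Condition (iii).} The number of points in $K_j$ is binomial with mean at least $cL$. For small $c_1$, the Chernoff bound shows that (iii) fails with probability $O(n^{-c})$.

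\emph{Condition (iv).} Call item $i$ \emph{central} if $t_i\in[1/2,1]$. Condition on values $t_1,\dots,t_n$ that satisfy (i) and have at least $c_1L$ central items. The vectors $a_i$ remain independent.

If $w(D)\ge0$, then $t(D)\ge0$ and $a(D)\in[0,2t(D)/\beta]^d$, since all prices are at least $1/2$. A nonempty $D$ with $t(D)\ge0$ contains an item with $0\le t_i\le\Lambda\le H\le\eta\beta$, so $a(D)$ has a conditional density bounded by $C$. If $D$ contains $J(D)$ central items, the estimate of Bobkov and Chistyakov improves this to $C(1+J(D))^{-d/2}$.

Let $\mathbf D$ be a random set that contains each item $i$ independently with probability $\sigma(t_i)$. It equals $D$ with probability $e^{t(D)-\Lambda}$. By the union bound, the conditional probability that (iv) fails is at most
\begin{equation}\label{eq:union}
C\beta^{-d}e^\Lambda\;\E\Big(1_{\{t(\mathbf D)\ge0\}}\,t(\mathbf D)^d\,e^{-t(\mathbf D)}\,(1+J(\mathbf D))^{-d/2}\Big),
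\end{equation}
where the expectation is over $\mathbf D$.

Each central item belongs to $\mathbf D$ with probability at least $1/2$. Hence $J(\mathbf D)\ge c_1L/4$ except with probability $n^{-c}$. Moreover, each central item contributes to $t(\mathbf D)$ an independent term that is bounded by $1$ and has variance at least $c$. By the classical Berry--Esseen inequality, $t(\mathbf D)$ lies in any given unit interval with probability at most $C/\sqrt L$. Summing over unit intervals bounds the expectation in \eqref{eq:union} by $CL^{-(d+1)/2}$. In view of \eqref{eq:H}, the whole of \eqref{eq:union} is at most $C\delta$.

By \eqref{eq:window}, the probability that (i) and (iii) hold while (iv) fails is at most $C\delta/\sqrt L$. We fix $\delta$ so that this is at most $1/(2\sqrt L)$. All four conditions then hold with probability at least $3/(2\sqrt L)-O(n^{-c})$.
\end{proof}

\section{The Expected Number of Pareto Optima}

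We derive an upper bound for smooth instances and a lower bound for fully random ones, and then combine the two.

\subsection{An Upper Bound on $\E(N)$}

Order $S$ by decreasing $V_0$, breaking ties in a fixed way, and let $\varepsilon>0$. For $k\in\{0,\dots,d\}$, say that $y$ \emph{$k$-threatens} $x$ if $y$ precedes $x$ and
\[
V_\ell(y)\ge V_\ell(x)-\varepsilon\ \text{ for }1\le\ell\le k,\qquad V_\ell(y)\ge V_\ell(x)\ \text{ for }k<\ell\le d.
\]
A \emph{record} of $T\subseteq S$ is an element of $T$ that no element of $T$ $0$-threatens. Let $r(T)$ be the number of records. The earliest solution that attains a given Pareto optimal vector is a record of $S$, so $N\le r(S)$.

Fix $T\subseteq S$. Item $i$ splits $T$ into two \emph{halves}, according to the $i$th coordinate. Let $R_i$ be the sum of their numbers of records, so that $r(T)\le R_i$. For $x\in T$ and $k\ge1$, let $F(x,k,i)$ be the event that
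\begin{itemize}
\item $x$ is a record of its own half, and
\item some element of the other half $k$-threatens $x$, but none $(k-1)$-threatens it.
\end{itemize}

\begin{lem}\label{lem:gap}
Let $V_0$ be deterministic. Suppose that $v_{ki}$ is independent of the other coefficients and has a density bounded by $\phi$. Then $R_i$ does not depend on $v_{ki}$, and
\[
\E\Big(\sum_{x\in T}1_{F(x,k,i)}\;\Big|\;\text{all coefficients except }v_{ki}\Big)\le\phi\varepsilon R_i .
\]
\end{lem}

\begin{proof}
The coefficient $v_{ki}$ cancels from all comparisons within a half. The records of the two halves are therefore determined by the other coefficients.

Let $x$ be one of these $R_i$ records. Let $Y$ consist of the elements of the other half that precede $x$ and satisfy the inequalities in the definition of a $k$-threat for all $\ell\ne k$. The set $Y$ does not depend on $v_{ki}$. The event $F(x,k,i)$ requires that $Y\neq\emptyset$ and
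\[
\max_{y\in Y}\big(V_k(y)-V_k(x)\big)\in[-\varepsilon,0).
\]
This maximum equals $(1-2x_i)v_{ki}$ plus a term that does not involve $v_{ki}$. Thus $v_{ki}$ must lie in a given interval of length $\varepsilon$.
\end{proof}

\begin{thm}\label{thm:upper}
For every zero-preserving $\phi$-smooth instance and every $p\ge1$,
\[
\big(\E(N^p)\big)^{1/p}\le2\big(2^{p+1}dn^2\phi+1\big)^d .
\]
In particular, $\E(N)\le2(4dn^2\phi+1)^d$.
\end{thm}

\begin{proof}
Let $M$ be the maximum of $\E(r(T)^p)$ over all $T\subseteq S$, and let $T$ attain it. Put $\varepsilon=1/(2^{p+1}dn\phi)$.

Consider first the records of $T$ that no element of $T$ $d$-threatens. Any two of them differ by more than $\varepsilon$ in one of the objectives $V_1,\dots,V_d$. The values of $V_k$ lie in an interval of length $\sum_i|v_{ki}|$. The number of these records is therefore at most
\[
B=\prod_{k=1}^d\Big(1+\frac1\varepsilon\sum_i|v_{ki}|\Big).
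\]

Let $x$ be any other record, and let $k\ge1$ be the smallest index such that some $y\in T$ $k$-threatens $x$. Then $V_k(y)<V_k(x)$. Hence $x$ and $y$ differ in an item $i$ for which $v_{ki}$ is not identically zero, and $F(x,k,i)$ occurs. Summing over the pairs $(k,i)$ with a nonzero coefficient, we get
\[
r(T)^p\le r(T)^{p-1}B+\sum_{k,i}R_i^{p-1}\sum_{x\in T}1_{F(x,k,i)} .
\]
Both halves are subsets of $S$, so $\E(R_i^p)\le2^pM$. H\"older's inequality and Lemma~\ref{lem:gap} now give
\[
M\le M^{1-1/p}\big(\E(B^p)\big)^{1/p}+dn\phi\varepsilon\,2^pM .
\]
The last term equals $M/2$. Consequently,
\begin{equation}\label{eq:moment}
\big(\E(N^p)\big)^{1/p}\le M^{1/p}\le2\big(\E(B^p)\big)^{1/p},
\end{equation}
and $B\le(1+n/\varepsilon)^d$ completes the proof.
\end{proof}

The following example, whose quadratic growth was found by Beier and V\"ocking (2004), shows that the order is correct for $d=1$.

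\begin{exmp}\label{ex}
Let $d=1$, $S=\{0,1\}^n$, and $V_0(x)=-\sum_i2^ix_i$. Let the profits $v_{1i}$ be uniform on $[0,1]$. A solution is Pareto optimal when the profit of each chosen item exceeds the total profit of the omitted items with a smaller index.

For $0<s<1$, let $g_j(s)\,ds$ be the expected number of such solutions on the first $j$ items whose omitted profit lies in $ds$. Item $j$ is either chosen, or omitted after an earlier omission, or the first item to be omitted. Hence $g_0=0$ and
\[
g_j(s)=(1-s)g_{j-1}(s)+\int_0^sg_{j-1}(s')\,ds'+1,
\]
which gives $g_j(s)=j$. The expected number of Pareto optima whose last chosen item is $j+1$ is thus $1+\int_0^1j(1-s)\,ds=1+j/2$. Adding the empty solution, we find $\E(N)=1+n+n(n-1)/4\ge n^2/4$. \hfill$\triangle$
\end{exmp}

\subsection{A Lower Bound on $\E(N_n)$}

Lemma~\ref{lem:good} yields many Pareto optima for each price vector. It remains to check that one solution is not counted at too many price vectors.

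\begin{thm}\label{thm:lower}
For the fully random instance with a regular density and all large $n$,
\[
\E(N_n)\ge c\Big(\frac{n^2}{\ln n}\Big)^d .
\]
\end{thm}

\begin{proof}
Call $x$ \emph{$\theta$-good} if its flip vectors satisfy conditions (i)--(iv) of Lemma~\ref{lem:good} at the prices $\theta$ and the scale $\beta(\theta)$. A $\theta$-good solution is Pareto optimal. By \eqref{eq:tilt}, \eqref{eq:H}, and the lemma,
\begin{equation}\label{eq:count}
\E\big(\#\{x: x\text{ is }\theta\text{-good}\}\big)\ge e^{H-A}L^{-1/2}\ge c\,n^dL^{-d/2}.
\end{equation}

Suppose that $x$ is both $\theta$-good and $\theta'$-good, and mark the quantities belonging to $\theta'$ with a prime. Then
\[
t_i'=t_i+\xi\cdot z_i,\qquad\text{where }\xi=\big(\beta'/\beta-1,\ \beta'(\theta'-\theta)\big).
\]
As $\psi$ is convex with derivative $\sigma$, the difference $\psi(t+s)-\psi(t)-\sigma(t)s$ is nonnegative. For $t\in[1/2,1]$ it is at least $c\min\{s^2,|s|\}$. Using (i) at both price vectors, (ii), (iii), and \eqref{eq:balls}, we obtain
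\[
A\ge\Lambda'-\Lambda\ge-|\xi|\sqrt L+cL\min\{|\xi|^2,|\xi|\}.
\]
For large $n$ this forces $|\xi|\le C/\sqrt L$, and hence $|\theta'-\theta|\le C\sqrt L/n$.

The set of prices at which a given solution is good therefore has volume at most $C(\sqrt L/n)^d$. Integrating \eqref{eq:count} over $\Theta$ gives $C(\sqrt L/n)^d\,\E(N_n)\ge c\,n^dL^{-d/2}$.
\end{proof}

\subsection{Asymptotic Behavior of $\Pi$ and $\Pi_0$}

We now introduce the dependence on $\phi$. Since $N\le2^n$, some upper limit on $\phi$ is unavoidable.

\begin{thm}\label{thm:main}
For every $d\ge1$ there are $c,C>0$ such that, for large $n$ and $1\le\phi\le2^{n/(8d)}$,
\[
c\Big(\frac{n^2\phi}{\ln n}\Big)^d\le\Pi(n,\phi)\le C(n^2\phi)^d,\qquad c(n^2\phi)^d\le\Pi_0(n,\phi)\le C(n^2\phi)^d .
\]
The lower bounds are attained with uniform densities on intervals.
\end{thm}

\begin{proof}
The upper bounds follow from Theorem~\ref{thm:upper}. For each lower bound we start from a base instance on at most $n/2$ items whose nonzero coefficients are uniform on $[0,1]$.

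For $\Pi$, take the fully random knapsack instance on $\lfloor n/2\rfloor$ items. Fix its weights at a realization for which the conditional mean of $N$ is at least the unconditional mean. By Theorem~\ref{thm:lower}, this base has $\E(N)\ge c(n^2/L)^d$.

For $\Pi_0$, take $d$ independent copies of Example~\ref{ex}, each on $b=\lfloor n/(2d)\rfloor$ items. Copy $k$ contributes its profit to $V_k$ only, and $V_0$ is minus the total weight. A solution that is Pareto optimal in every copy is Pareto optimal overall, since matching its profit in a copy takes at least its weight in that copy. This base has $\E(N)\ge(b^2/4)^d$.

If $\phi<2$, the base suffices, padded with items that are never chosen. Otherwise, divide its coefficients by $\phi$ and put $j_0=\lfloor\log_2\phi\rfloor-1$. Note that $b\ge n/(4d)$ and $j_0\le b/2$. For each $k$, add $b$ new items. Their \emph{nominal} values in objective $k$ are $2^j/\phi$ for $j=0,\dots,j_0-1$, and $2^{j_0}/\phi$ for the remaining $b-j_0$ items. Their nominal values in the other linear objectives are zero. Every new coefficient is its nominal value plus an independent uniform variable on $[0,1/\phi]$, and so lies in $[0,1]$. Any leftover items are never chosen.

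Since $2^{j_0}>\phi/4$, every multiple of $1/\phi$ in $[0,b/8]$ is the nominal sum of a subset of the items added for objective $k$. For each $g\in\{0,\dots,\lfloor b\phi/(16n)\rfloor\}^d$ we can thus fix a set $z(g)$ of new items with nominal sum $2ng/\phi$. The feasible solutions are the pairs $(x,z(g))$ with $x$ a base solution. We set
\[
V_0(x,z(g))=V_0(x)-W\sum_kg_k,
\]
where $W$ exceeds the difference between any two base values of $V_0$.

For $k\ge1$, the value $V_k(x,z(g))$ lies in $[2ng_k/\phi,\,(2g_k+1)n/\phi]$. If $V(x',z(g'))\ge V(x,z(g))$, then the linear objectives force $g'\ge g$, and $V_0$ then forces $g'=g$. Each $g$ therefore contributes a separate copy of the Pareto set of the base. The number of copies is at least $(b\phi/(16n))^d\ge(\phi/(64d))^d$.
\end{proof}

\section{The Exact Order for Gaussian Coefficients}

In this section, $f$ is the standard Gaussian density on $\R^{d+1}$. We show that Theorem~\ref{thm:lower} is sharp. The reason is that Pareto optima with almost the same objective vector typically differ in at least $cL$ items, so that Lemma~\ref{lem:gap} counts each of them many times.

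The proof of \eqref{eq:moment} does not use that the coefficients are bounded. Applying it conditionally on $V_0$, with $\phi=1$, gives
\begin{equation}\label{eq:gauss}
\E(N_n)\le Cn^{2d},\qquad\E(N_n^2)\le Cn^{4d}.
\end{equation}

\subsection{Distance to the Convex Hull}

\begin{lem}\label{lem:subset}
For every $\kappa>0$ there is a $C_\kappa$ such that the following holds for large $n$. Given $\lceil C_\kappa L\rceil$ independent standard Gaussian vectors in $\R^d$, with probability at least $1-n^{-\kappa}$ every point of norm at most $L$ is within $2/n$ of a subset sum.
\end{lem}

\begin{proof}
We use two batches of vectors. Let $\mathbb B$ be the unit ball, $U_0=\mathbb B/n$, and $U_j=U_{j-1}\cup((U_{j-1}+a_j)\cap\mathbb B)$, where $a_1,a_2,\dots$ is the first batch. Every point of $U_j$ is within $1/n$ of a subset sum.

Let $\mu$ be the fraction of $\mathbb B$ covered by $U_{j-1}$. The increase of this fraction in step $j$ is at most $\min\{\mu,1-\mu\}\le2\mu(1-\mu)$. Its conditional mean is at least $2\gamma\mu(1-\mu)$ for a constant $\gamma>0$, because the Gaussian density is bounded below on $2\mathbb B$. With conditional probability at least $\gamma/2$, the increase is therefore at least $\gamma\mu(1-\mu)$, in which case $\mu/(1-\mu)$ grows by a factor of at least $1+\gamma$.

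Initially $\mu=n^{-d}$. By the Chernoff bound, after $O(L)$ steps we have $1-\mu<(2n)^{-d}$, except with probability $n^{-\kappa}/2$. The covered set then meets every ball of radius $1/(2n)$ in $\mathbb B$. Hence every point of $\mathbb B$ is within $2/n$ of a subset sum of the first batch.

Now fix a target $\tau$ in a $1/2$-net of $L\mathbb B$ with $O(L^d)$ points, and go through the second batch. Whenever the current target has norm above $1/2$ and the next vector is within $1/4$ of $\tau/(2|\tau|)$, subtract that vector from $\tau$. This happens with probability at least $c$ and reduces $|\tau|$ by at least $1/4$. After $O(L)$ steps we have $|\tau|\le1/2$, except with probability $n^{-\kappa-1}$. A union bound over the net shows that the second batch can move every point of $L\mathbb B$ into $\mathbb B$.
\end{proof}

Let $\rho=n/\sqrt{2\pi}$ and $\bar V(x)=\rho^{-1}\sum_i(x_i-\frac12)v_i$.

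\begin{lem}\label{lem:hull}
With probability $1-O(1/n)$, we have $\max_i|v_i|\le L$, and for every Pareto optimal $x$ there is a unit vector $u$ with
\[
\sum_i(u\cdot w_i^x)^+\le CL^2/n\qquad\text{and}\qquad|u-\bar V(x)|\le n^{-0.21}.
\]
\end{lem}

\begin{proof}
Take an $n^{-3}$-net of the unit sphere with $O(n^{3d})$ points, and let $m=\lceil C_{3d+1}L\rceil$. For a net point $\hat u$, let $\hat x$ be the solution that chooses the items with $\hat u\cdot v_i>0$. With probability $1-O(1/n)$, we have $\max_i|v_i|\le C\sqrt L$, and every net point has the following properties.
\begin{enumerate}
\item[(a)] At most $3d$ items satisfy $|\hat u\cdot v_i|\le n^{-2}$.
\item[(b)] The $m$ items with the smallest $|\hat u\cdot v_i|$ satisfy $|\hat u\cdot v_i|\le CL/n$.
\item[(c)] The projections on $\hat u^\perp$ of the flip vectors at $\hat x$ of these $m$ items satisfy the conclusion of Lemma~\ref{lem:subset}.
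\item[(d)] $\big|\frac12\sum_i|\hat u\cdot v_i|-\rho\big|\le\frac12n^{0.55}$.
\end{enumerate}
Indeed, for one net point each property fails with probability at most $n^{-3d-1}$. This follows from a union bound for (a), the Chernoff bound for (b), and Gaussian concentration for (d). For (c), note that the projections are independent standard Gaussians given the numbers $\hat u\cdot v_i$.

Let $x$ be Pareto optimal, and let $Z=\{\sum_i\alpha_iv_i:\alpha\in[0,1]^n\}$ be the convex hull of the objective vectors. Let $s\ge0$ be maximal such that $z=V(x)+s\one\in Z$. Let $u$ be an outer unit normal of $Z$ at $z$, and $\hat u$ a net point within $n^{-3}$ of $u$.

Write $z=\sum_i\alpha_iv_i$. Since $z$ maximizes the inner product with $u$ over $Z$, we have $\alpha_i=\hat x_i$ whenever $|\hat u\cdot v_i|>n^{-2}$. By (a), the vector $z-V(\hat x)$ has norm at most $L$, and its component along $\hat u$ is $O(n^{-2})$. By (b) and (c), switching some of the $m$ items in $\hat x$ yields a solution $y$ with $|V(y)-z|\le CL^2/n$. As $y$ does not dominate $x$, we have $s\le CL^2/n$. The first claim follows from
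\[
\sum_i(u\cdot w_i^x)^+=\max_y\,u\cdot\big(V(y)-V(x)\big)=s\,u\cdot\one .
\]

Property (d) extends to all unit vectors with the bound $n^{0.55}$. Hence $|\bar V(x)|\le1+Cn^{-0.45}$ and
\[
u\cdot\bar V(x)=\rho^{-1}\Big(\tfrac12\sum_i|u\cdot v_i|-\sum_i(u\cdot w^x_i)^+\Big)\ge1-Cn^{-0.45}.
\]
Thus $|u-\bar V(x)|^2\le Cn^{-0.45}$, which gives the second claim.
\end{proof}

\subsection{Hamming Distance and Near Ties}

Let $h=\lceil\delta'L\rceil$ and $\varepsilon=h/(4dn)$, where $\delta'\in(0,1)$ is a constant. Call a Pareto optimal $x$ \emph{crowded} if some solution $y$ at Hamming distance between $1$ and $h$ from $x$ satisfies $|V_k(y)-V_k(x)|\le\varepsilon$ for $k=0,\dots,d$.

\begin{lem}\label{lem:crowded}
If $\delta'$ is small enough, the expected number of crowded solutions is $O(n^{2d-1/20})$.
\end{lem}

\begin{proof}
By \eqref{eq:gauss} and the Cauchy--Schwarz inequality, the complement of the event in Lemma~\ref{lem:hull} contributes $O(n^{2d-1/2})$. Suppose that the event occurs. Let $x$ be crowded, let $D$ be the set of items in which it differs from $y$, and let $u$ be given by that lemma. Then $|w^x(D)|\le C\varepsilon$ and
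\[
\sum_{i\in D}|u\cdot w_i^x|=2\sum_{i\in D}(u\cdot w_i^x)^+-u\cdot w^x(D)\le CL^2/n .
\]
Fix in advance a maximal $1/n$-separated subset of the unit sphere, and let $\hat u$ be its point closest to $u$. Since $|D|\le h$ and $|v_i|\le L$, we obtain
\begin{equation}\label{eq:short}
\sum_{i\in D}|\hat u\cdot w_i^x|\le CL^2/n,\qquad|w^x(D)|\le C\varepsilon .
\end{equation}
Moreover, $\hat u$ is within $n^{-1/5}$ of $\rho^{-1}\sum_{i\notin D}(x_i-\frac12)v_i$. Finally, the restriction of $x$ to the items outside $D$ is Pareto optimal in the instance formed by those items.

We count the pairs $(x,\hat u)$ with these properties for each $D$ of size $j$. There are at most $(2n)^j/j!$ choices for $D$ and the coordinates of $x$ in $D$. Condition on the items outside $D$. They determine the possible restrictions of $x$, whose expected number is at most $Cn^{2d}$ by \eqref{eq:gauss}. For each restriction, they leave $O(n^{4d/5})$ choices of $\hat u$.

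The flip vectors in $D$ are still independent standard Gaussians, and their components along $\hat u$ are independent of their projections on $\hat u^\perp$. An $\ell^1$-ball of radius $r$ in $\R^j$ has volume $(2r)^j/j!$. Therefore \eqref{eq:short} has conditional probability at most $C\varepsilon^d(CL^2/n)^j/j!$. The expected count is at most
\[
Cn^{2d+4d/5}\,\varepsilon^d\sum_{j=1}^h\frac{(CL^2)^j}{(j!)^2}\le Cn^{2d-d/5}L^d\Big(\frac{CL}h\Big)^{2h}.
\]
Here we used $\sum_{j\le h}\lambda^j/j!\le(e\lambda/h)^h$ for $\lambda\ge h$. The constants do not depend on $\delta'$. For small $\delta'$ and large $n$, the last factor is at most $n^{1/10}$.
\end{proof}

\begin{thm}\label{thm:gauss}
For the fully random instance with standard Gaussian items and all large $n$,
\[
c\Big(\frac{n^2}{\ln n}\Big)^d\le\E(N_n)\le C\Big(\frac{n^2}{\ln n}\Big)^d .
\]
\end{thm}

\begin{proof}
The lower bound is Theorem~\ref{thm:lower}. For the upper bound, fix $\delta'$ as in Lemma~\ref{lem:crowded} and partition $\R^{d+1}$ into half-open grid cubes of side $\varepsilon$. Group the cubes into diagonals, two cubes being on the same diagonal if they differ by a multiple of $\varepsilon\one$. On each diagonal, at most one cube contains Pareto optimal vectors. The number of such cubes is therefore at most $(d+1)(2+\varepsilon^{-1}\sum_i|v_i|)^d$, which has mean $O((n^2/L)^d)$.

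In each of these cubes, set aside the Pareto optimal solution $y$ with the largest $V_0$. It $d$-threatens every other Pareto optimal $x$ in the cube. Unless $x$ is crowded, $x$ and $y$ differ in more than $h$ items.

For each such item $i$, take the smallest $k$ for which $x$ is $k$-threatened by a solution that differs from $x$ in item $i$. Then $k\ge1$, and $F(x,k,i)$ occurs with $T=S$. We apply Lemma~\ref{lem:gap} conditionally on $V_0$, with $\phi=1$, and note that $\E(R_i)=2\E(N_{n-1})$. The expected number of solutions $x$ of this kind is at most
\[
\frac1h\cdot dn\cdot\varepsilon\cdot2\E(N_{n-1})=\frac12\E(N_{n-1}).
\]
Together with Lemma~\ref{lem:crowded}, this gives $\E(N_n)\le C(n^2/L)^d+\frac12\E(N_{n-1})$ for large $n$. Since $n^2/\ln n$ is increasing, the theorem follows by induction.
\end{proof}

\section{Discussion}

The exponents of $n$ and $\phi$ in the smoothed number of Pareto optima are $2d$ and $d$. In particular, on some smooth instances every algorithm that lists the Pareto set needs expected time $\Omega((n^2\phi/\ln n)^d)$.

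We have not determined the exact order of $\Pi(n,\phi)$ for $d\ge2$, where a factor $\ln^dn$ separates our bounds. Theorem~\ref{thm:gauss} shows that Gaussian items cannot close this gap. For $d=1$, Example~\ref{ex} closes it by a careful choice of $V_0$, and we do not know whether a similar choice exists for larger $d$.

For fully random instances, it is natural to ask whether $\E(N_n)/(n^2/\ln n)^d$ converges, and whether $N_n$ is concentrated around its mean. We also expect the upper bound of Theorem~\ref{thm:gauss} to hold for uniform weights and profits. Our proof does not cover that case, because Section~5 uses rotation invariance.

\section*{References}
\begin{description}
\item[\sc Achlioptas, D., and A. Coja-Oghlan (2008),] ``Algorithmic Barriers from Phase Transitions,'' \emph{Proceedings of FOCS 2008}, 793--802.
\item[\sc Beier, R., H. R\"oglin, and B. V\"ocking (2007),] ``The Smoothed Number of Pareto Optimal Solutions in Bicriteria Integer Optimization,'' \emph{Proceedings of IPCO 2007}, 53--67.
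\item[\sc Beier, R., and B. V\"ocking (2004),] ``Random Knapsack in Expected Polynomial Time,'' \emph{Journal of Computer and System Sciences, 69}, 306--329.
\item[\sc Bentkus, V. (2003),] ``On the Dependence of the Berry--Esseen Bound on Dimension,'' \emph{Journal of Statistical Planning and Inference, 113}, 385--402.
\item[\sc Bobkov, S.G., and G.P. Chistyakov (2014),] ``Bounds on the Maximum of the Density for Sums of Independent Random Variables,'' \emph{Journal of Mathematical Sciences, 199}, 100--106.
\item[\sc Brunsch, T., N. Goyal, L. Rademacher, and H. R\"oglin (2014),] ``Lower Bounds for the Average and Smoothed Number of Pareto-Optima,'' \emph{Theory of Computing, 10}, 237--256.
\item[\sc Brunsch, T., and H. R\"oglin (2015),] ``Improved Smoothed Analysis of Multiobjective Optimization,'' \emph{Journal of the ACM, 62}, Article 4.
\item[\sc Dyer, M.E., and A.M. Frieze (1989),] ``Probabilistic Analysis of the Multidimensional Knapsack Problem,'' \emph{Mathematics of Operations Research, 14}, 162--176.
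\item[\sc Herings, P.J.J., A. Predtetchinski, and C. Seel (2026),] ``The Expected Number of Pairwise Stable Networks,'' arXiv:2606.23440.
\item[\sc Knuth, D.E. (1976),] \emph{Mariages Stables}, Les Presses de l'Universit\'e de Montr\'eal, Montreal.
\item[\sc Lueker, G.S. (1998),] ``Exponentially Small Bounds on the Expected Optimum of the Partition and Subset Sum Problems,'' \emph{Random Structures and Algorithms, 12}, 51--62.
\item[\sc Moitra, A., and R. O'Donnell (2012),] ``Pareto Optimal Solutions for Smoothed Analysts,'' \emph{SIAM Journal on Computing, 41}, 1266--1284.
\item[\sc R\"oglin, H. (2021),] ``Smoothed Analysis of Pareto Curves in Multiobjective Optimization,'' in T. Roughgarden (ed.), \emph{Beyond the Worst-Case Analysis of Algorithms}, Cambridge University Press, Cambridge.
\item[\sc R\"oglin, H., and S.-H. Teng (2009),] ``Smoothed Analysis of Multiobjective Optimization,'' \emph{Proceedings of FOCS 2009}, 681--690.
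\end{description}

\end{document}
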